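\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\To}{\mathcal{T}}
\newcommand{\Bo}{\mathcal{B}}
\newcommand{\Eo}{\mathcal{E}}
\newcommand{\Jo}{\mathcal{J}}
\newcommand{\So}{\mathcal{S}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\yr}{y^{\mathrm{ref}}}

\begin{document}

\title{Exact sidewise and tracking controllability\\ for multi-dimensional semilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In one space dimension, the wave equation can be solved in the direction of the space variable. In dimension $d\geq2$ this sidewise Cauchy problem is ill posed, and for the linear equation it has in general no solution. We prove that nonlinearity restores existence. If $g$ is a polynomial of odd degree at least three, the equation $\partial_{tt}y-\Delta y+g(y)=h$ has, in any bounded part of a slab $0<x_d<L$, a smooth solution with arbitrary smooth Cauchy data on \emph{both} faces. No smallness, sign or subcriticality condition is needed, and the statement is false for every other polynomial. As a consequence, a control acting near the boundary of a domain can force the solution to follow exactly any smooth profile on a flat hypersurface, or any free solution on a convex subset, while also reaching a final state. The solution is the limit of an explicit iteration which converges super-linearly.
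\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$, $d\geq2$, be a smooth bounded domain, $\omega\subset\Omega$ an open set and $T>0$. With $Q_T:=(0,T)\times\Omega$ and $\Box:=\partial_{tt}-\Delta$, the control system under study is
\begin{equation}\label{eq:wave}
\left\{
\begin{aligned}
&\Box y+g(y)=f1_\omega &&\text{in } Q_T,\\
&y=0 &&\text{on }(0,T)\times\partial\Omega .
\end{aligned}\right.
\end{equation}

Exact controllability asks for a control $f$ joining two given states. Fu, Yong and Zhang \cite{FYZ} proved it under a multiplier condition when $g(r)=o(|r|\ln^{1/2}|r|)$. Lemoine and M\"unch \cite{LM} gave a constructive proof, under close hypotheses, by a damped Newton method. For the logarithmic exponent $3/2$, see \cite{CLM} and its references. Defocusing subcritical powers are treated in \cite{DLZ,JL}, in a time which depends on the size of the data. These proofs transfer to \eqref{eq:wave}, through an observability inequality, a property that the linear equation already has.

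More is known for $d=1$, because $x$ can then serve as the evolution variable. This \emph{sidewise} point of view underlies the method of Cirin\`a \cite{Ci} and the optimal logarithmic exponent $2$ of Zuazua \cite{Zu}. It also gives \emph{tracking} (or nodal profile) controllability: the Cauchy data of $y$ at a point far from the control can be prescribed during a whole time interval \cite{GHS,Li,SZ}.

For $d\geq2$ this tool is lost. The Cauchy problem on a timelike hyperplane is one of Hadamard's examples of an ill-posed problem \cite{Ha}. The traces of a linear wave obey hidden analyticity constraints, so that arbitrary smooth profiles cannot be tracked, whatever the time and the size of the control. The linear sidewise observability estimates of Dehman and Zuazua \cite{DZ} hold under microlocal restrictions on the data. For nonlinear equations, M\'etivier \cite{Me2} showed that hyperbolicity remains necessary for well-posedness.

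Our main result is that \emph{existence} nevertheless holds for all smooth data under the hypothesis
\begin{enumerate}[label=$\bf (H_1)$,leftmargin=1.5cm]
\item\label{H1} $g$ is a real polynomial of odd degree $p\geq3$.
\end{enumerate}
One may even prescribe the Cauchy data on a second hyperplane. Write $x=(x',x_d)$.

\begin{theorem}\label{th:side}
Let $d\geq2$, $L>0$, and let $\mathcal O$ be a nonempty bounded open subset of $\R^d_{t,x'}$. Assume \ref{H1}. For all $h\in C^\infty(\R^{1+d})$ and all $\phi_0,\phi_1,\psi_0,\psi_1\in C^\infty(\R^d)$, there exists $y\in C^\infty(\mathcal O\times[0,L])$ such that
\begin{equation}\label{eq:side}
\left\{
\begin{aligned}
&\Box y+g(y)=h &&\text{in }\mathcal O\times(0,L),\\
&(y,\partial_{x_d}y)=(\phi_0,\phi_1) &&\text{on }\mathcal O\times\{0\},\\
&(y,\partial_{x_d}y)=(\psi_0,\psi_1) &&\text{on }\mathcal O\times\{L\}.
\end{aligned}\right.
\end{equation}
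This conclusion is false for every real polynomial $g$ which does not satisfy \ref{H1}.
\end{theorem}

The source $h$ is given and may be zero. The freedom that we use lies in waves travelling almost parallel to the faces. For instance, any two smooth solutions of $\Box y\pm y^3=0$, however large, can be joined in any bounded region across an arbitrarily thin timelike slab.

To state the consequence for \eqref{eq:wave}, let $\ell(\Omega)$ be the width of $\Omega$, that is, the least distance between two parallel hyperplanes enclosing it. We assume
\begin{enumerate}[label=$\bf (H_0)$,leftmargin=1.5cm]
\item\label{H0} $\omega$ is the intersection of $\Omega$ with a neighborhood of $\partial\Omega$, and $\ell(\Omega)<T_1<T_2<T-\ell(\Omega)$.
\end{enumerate}

\begin{theorem}\label{th:track}
Assume \ref{H0} and \ref{H1}. Let $y^{\rm in},y^{\rm out}\in C^\infty(\overline{Q_T})$ solve \eqref{eq:wave} with $f=0$. Choose one of the following two requirements.
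\begin{enumerate}[label=(\alph*)]
\item $(y,\partial_{\mathbf n}y)=(\phi_0,\phi_1)$ on $[T_1,T_2]\times\Gamma$. Here $\Gamma\subset\Omega$ is a compact subset of a hyperplane with unit normal $\mathbf n$, and $\phi_0,\phi_1\in C^\infty(\R^{1+d})$ are arbitrary.
\item $y=v$ on $[T_1,T_2]\times\mathcal D$. Here $\mathcal D\subset\Omega$ is compact and convex, and $v$ is any smooth solution of $\Box v+g(v)=0$ near $[0,T]\times\mathcal D$.
\end{enumerate}
Then there exist $f,y\in C^\infty(\overline{Q_T})$, with $f=0$ for $x\in\Omega\setminus\omega$, such that $y$ solves \eqref{eq:wave}, meets this requirement, and satisfies
$$(y,\partial_ty)(0)=(y^{\rm in},\partial_ty^{\rm in})(0),\qquad (y,\partial_ty)(T)=(y^{\rm out},\partial_ty^{\rm out})(T).$$
\end{theorem}

If $g(0)=0$, the system may start and end at rest. If $g(r)=r^3$ and $d\leq3$, smooth solutions are global, so the initial and final states may be any elements of $C_c^\infty(\Omega)^2$. To our knowledge, exact tracking of arbitrary smooth profiles was not known for a multi-dimensional wave equation.

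Newton's method cannot be started from an arbitrary guess here, since the linearization of \eqref{eq:side} is in general not solvable. As in Coron's return method \cite{Co}, we first build a reference around which the linearized equation behaves better. It contains high-frequency waves, called \emph{pumps}, in thin layers which accumulate at the faces. A further wave in a layer, the \emph{signal}, resonates with the pump and produces a prescribed low-frequency source there. We can thus correct an error in the slab by solving a hyperbolic problem in time, and then cut the correction off in a layer at the price of a much smaller error. The next layer deals with that error.

Several ingredients have antecedents. We use multiphase geometric optics \cite{JMR}. The creation of new directions by three interacting waves goes back to Rauch and Reed \cite{RR} and Beals \cite{Be}, and control through nonlinear mode interactions to Agrachev and Sarychev \cite{AS}. Layers of waves accumulating at a hypersurface appear in the non-uniqueness constructions of Alinhac and Baouendi \cite{AB} and M\'etivier \cite{Me1}. The removal of errors by oscillations and the smoothing step follow Nash \cite{Na1,Na2}. The concentrated pumps of Section \ref{sec:init} are in the spirit of intermittent convex integration \cite{BV}.

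Section \ref{sec:profiles} introduces the oscillating profiles. Section \ref{sec:conv} constructs the iteration and proves the existence part of Theorem \ref{th:side}. Section \ref{sec:control} proves its converse part and Theorem \ref{th:track}. Section \ref{sec:comments} contains comments, and the appendix a linear estimate.

\paragraph{Notations.} Data and solutions are real valued, and $c\neq0$ is the leading coefficient of $g$. We fix
$$b:=d+16,\qquad \kappa:=4p(b+1),\qquad K:=4p+2,\qquad n_0:=d+8,\qquad \Lambda_k:=2^{\kappa^k}\quad(k\geq1).$$
Thus $\Lambda_{k+1}=\Lambda_k^\kappa$. Constants may depend on the data of \eqref{eq:side}, on the number of derivatives taken, and on the index $l$ of the inductions below. They never depend on the parameters $\Lambda$, $k$, $k_0$ or on the amplitudes $a$, $a_k$.

\section{Oscillating profiles and their properties}\label{sec:profiles}

\subsection{Reduction of the problem}

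In Sections \ref{sec:profiles} and \ref{sec:conv} we assume \ref{H1}. After a dilation, which multiplies $g$ by $L^2$, we may take $L=1$. After a translation, $\mathcal O\subset\{0<\nu t<1/p\}$ for some $\nu>0$. We use $\nu t$ and $(x_1-t)/\nu$ as new variables, still called $t$ and $x_1$, and we write $s:=x_d$. Then $\Box$ becomes
$$P:=Q-\partial_s^2,\qquad Q:=\nu^2\partial_t^2-2\partial_t\partial_{x_1}-\sum_{1<i<d}\partial_{x_i}^2 .$$
We cut off the data and $h$ for large $|x'|$ and extend them periodically in $x'$, the period being a large multiple of $2\pi$. Let $\mathbb T$ be the resulting torus, and set
$$I:=[0,1/p],\qquad X:=I\times\mathbb T\times[0,1],\qquad \sigma:=\min(s,1-s),\qquad R(y):=Py+g(y)-h .$$
A function in $C^\infty(X)$ is \emph{flat} if it vanishes to infinite order at $s=0$ and $s=1$.

The equation $\partial_s^2y=Qy+g(y)-h$ determines all the normal derivatives on the faces from the Cauchy data. By Borel's lemma, some $v\in C^\infty(X)$ has the prescribed Cauchy data and is such that $R(v)$ is flat. We fix this $v$. It suffices to find
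\begin{equation}\label{eq:goal}
y\in C^\infty(X)\quad\text{with}\quad R(y)=0\quad\text{and}\quad y-v\ \text{flat}.
\end{equation}

We also fix an open interval $I'\supset I$ of length $\pi/(p-1)$ and a linear extension operator $\Eo:C^\infty(I)\to C_c^\infty(I')$ which is bounded in every $C^m$ norm, $m\geq0$ (Seeley \cite{Se}). It acts on the variable $t$ only.

\subsection{Profiles}

Let $\Lambda$ be one of the numbers $\Lambda_k$, and $\mu:=\Lambda^b$. A \emph{profile} is a smooth function $Y(t,x,\theta)$ which is $2\pi$-periodic in $\theta_1$ and $\theta_2$. We denote its mean in $\theta$ by $\av Y$ and its oscillating part by $Y^*:=Y-\av Y$. We set
$$Y^\sharp(t,x):=Y\Big(t,x,\ t-\frac{\mu^2}2x_1+\mu s,\ t-\frac{\mu^2}2x_1-\mu s\Big),$$
which is periodic in $x_1$ because $\mu^2/2$ is an integer. With $D:=\partial_{\theta_1}+\partial_{\theta_2}$ and $D':=\partial_{\theta_1}-\partial_{\theta_2}$, the chain rule gives $P(Y^\sharp)=(\Lo Y)^\sharp$, where $\Lo=\mu^2\Lo_0+\Lo'$ and
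$$\Lo_0:=D\partial_t+4\partial_{\theta_1}\partial_{\theta_2},\qquad
\Lo':=\nu^2(\partial_t+D)^2-2(\partial_t+D)\partial_{x_1}-\sum_{1<i<d}\partial_{x_i}^2-\partial_s^2-2\mu D'\partial_s .$$
On functions independent of $\theta$, $\Lo$ coincides with $P$.

For a weight $\eta=\eta(s)\geq0$, we write
$$\begin{aligned}
Y=O(\eta)&\quad\text{if}\quad |\partial_{t,x'}^\alpha\partial_s^i\partial_\theta^\beta Y|\leq C_{\alpha i\beta}\,\eta\,\Lambda^{|\alpha|+i+2|\beta|}\quad\text{for all }\alpha,i,\beta,\\
Y=\Ot(\eta)&\quad\text{if}\quad |\partial_{t,x'}^\alpha\partial_s^i\partial_\theta^\beta Y|\leq C_{\alpha i\beta}\,\eta\,\Lambda^{i+2|\beta|}\quad\text{for all }\alpha,i,\beta .
\end{aligned}$$
In the second, stronger, notion the tangential derivatives cost nothing. For both notions, the weight of a product is the product of the weights, and $\Lo'$ multiplies the weight by $\mu\Lambda^3$.

The \emph{level} of the mode $e^{i(m_1\theta_1+m_2\theta_2)}$ is the distance from $m_1+m_2$ to $2(p-1)\Z$. Let $\Pi_j$, $0\leq j\leq p-1$, be the projection on the modes of level $j$. It is a finite linear combination of translations in $\theta$. Hence it preserves the above estimates and commutes with $\Lo_0$ and $\Lo'$. Given an amplitude $a\in(0,1]$, we write
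$$Y=O_\pm(\eta)\quad\text{if}\quad \Pi_jY=O(a^{\pm j}\eta)\ \text{ for all } j .$$
By the triangle inequality, $\Pi_n(\Pi_iY\,\Pi_jW)=0$ unless $n\leq i+j$ and $j\leq i+n$. Therefore
\begin{equation}\label{eq:rules}
O_+(\eta)\,O_\pm(\eta')=O_\pm(\eta\eta'),\qquad \av{O_-(\eta)}=O(\eta),\qquad O(\eta)\subset O_-(\eta)\subset O(a^{1-p}\eta).
\end{equation}

The \emph{pump} is the profile
$$F(\theta):=F_0(\theta_1)+F_0(\theta_2),\qquad F_0(\theta_1):=\sum_{|m|\leq\Lambda^2,\ m\equiv\pm1\ \mathrm{mod}\ 2(p-1)}m^{-2}e^{im\theta_1}.$$
It satisfies $F=\Pi_1F=\Ot(1)$, and $\Lo_0(\rho(s)F)=0$ for every function $\rho$. Since $p$ is odd, all modes of $F^p$ have $m_1+m_2$ odd, so that $\av{F^p}=0$.

\subsection{Three linear operators}

The first operator removes oscillating errors.

\begin{lemma}\label{lem:T}
There is a linear operator $\To$ on profiles of zero mean such that $\Lo_0\To Y=Y$. It commutes with the $\Pi_j$ and does not enlarge supports in $s$. It maps $O(\eta)$ to $O(\Lambda^4\eta)$ and $\Ot(\eta)$ to $\Ot(\Lambda^4\eta)$.
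\end{lemma}

\begin{proof}
On the Fourier coefficient of index $m=(m_1,m_2)\neq0$, $\Lo_0$ acts as $in\partial_t-4m_1m_2$, where $n:=m_1+m_2$. We set
$$(\To Y)_m:=\frac{Y_m}{4m_1^2}\quad\text{if }n=0,\qquad
(\To Y)_m(t):=\frac1{in}\int_0^\infty e^{-4im_1m_2\tau/n}(\Eo Y_m)(t-\tau)\,d\tau\quad\text{if }n\neq0 .$$
This defines a real profile which solves the equation. All derivatives in $(t,x)$ fall on $\Eo Y_m$, and the integration is over an interval of bounded length. So $(\To Y)_m$ obeys the same bounds as $Y_m$. Integration by parts in $\theta$ puts a factor $(1+|m|/\Lambda^2)^{-N}$ in these bounds, for any $N$. Summing over $m\in\Z^2$ costs $\Lambda^4$.
\end{proof}

The second operator gives the signal which produces a prescribed source.

\begin{lemma}\label{lem:B}
There is a linear operator $\Bo$ from functions $r(t,x)$ to profiles, which does not enlarge supports in $s$, such that $\Lo_0\Bo r=0$ and $\Bo r=\Pi_{p-1}\Bo r$. For every $N$,
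$$\begin{aligned}
r=O(\eta)&\ \Longrightarrow\ \Bo r=O(\Lambda^5\eta),&&\av{F^{p-1}\Bo r}-r=O(\Lambda^{-N}\eta),\\
r=\Ot(\eta)&\ \Longrightarrow\ \Bo r=\Ot(\eta),&&\av{F^{p-1}\Bo r}-r=\Ot(\Lambda^{-N}\eta).
\end{aligned}$$
\end{lemma}

\begin{proof}
Let $q:=(p-1)/2$, and let $\mathsf M$ be the set of odd multiples of $q$. The functions $e^{2imt}$, $m\in\mathsf M$, form an orthogonal basis of $L^2(I')$. Hence, on $I$,
$$r=\sum_{m\in\mathsf M}r_m(x)e^{2imt},\qquad r_m:=\frac1{|I'|}\int_{I'}\Eo r\;e^{-2imt}\,dt .$$
Put $\gamma_m:=\av{F^{p-1}e^{-im(\theta_1+\theta_2)}}=\gamma_{-m}$. Let $m\in\mathsf M$ with $|m|\leq\Lambda^2/2$. Then $m\equiv\pm q$ modulo $4q$. So $m$ is the sum of $q-1$ frequencies $\pm1$ and of the frequency $m\mp(q-1)$, all of which occur in $F_0$. Since the Fourier coefficients of $F_0$ are nonnegative,
$$\gamma_m\geq\big(\widehat{F_0^{\,q}}(m)\big)^2\geq(|m|+q)^{-4}.$$
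We define
$$\Bo r:=\sum_{m\in\mathsf M,\ |m|\leq\Lambda^2/2}\frac{r_m(x)}{\gamma_m}\,e^{im(2t-\theta_1-\theta_2)} .$$
Each term has level $p-1$. It is annihilated by $\Lo_0$, because $(-2im)(2im)-4m^2=0$. Moreover, $\av{F^{p-1}\Bo r}$ is the series of $r$ truncated to $|m|\leq\Lambda^2/2$.

Integration by parts in $t$ gives $r_m$ and its derivatives a factor $(1+|m|/\Lambda)^{-N}$ if $r=O(\eta)$, and a factor $|m|^{-N}$ if $r=\Ot(\eta)$, for any $N$. The four estimates follow by summation.
\end{proof}

The third operator prevents constants from accumulating along the iteration.

\begin{lemma}\label{lem:J}
Let $\lambda:=\Lambda^{4b+4}$, and let $u=Y^\sharp$, where $Y=O(\Lambda)$ is supported in $\{\sigma\geq1/\Lambda\}$. For $\Lambda$ large, there is a function $\Jo u$ supported in $\{\sigma\geq1/(2\Lambda)\}$ such that
$$\|\Jo u\|_{C^m}\leq\Theta_m\lambda^{m+1},\qquad \|\Jo u-u\|_{C^2}\leq C_N\Lambda^{-N}\qquad\text{for all } m,N .$$
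The constants $\Theta_m$ do not depend on the constants implicit in $Y=O(\Lambda)$.
\end{lemma}

\begin{proof}
Fix a real Schwartz function $\varrho$ on $\R^{1+d}$ with $\widehat\varrho=1$ near $0$, and put $\varrho_\lambda:=\lambda^{1+d}\varrho(\lambda\,\cdot)$. Extend $u$ by zero in $s$. Set $\Jo u:=\zeta(\Lambda\sigma)\,(\varrho_\lambda*\Eo u)$, where the cutoff $\zeta$ vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$.

Then $\|\Jo u\|_{C^m}\leq\Theta_m\lambda^m\|u\|_{C^0}$, and $\|u\|_{C^0}\leq\lambda$ for $\Lambda$ large. Since $\mu^2\Lambda^2=\lambda^{1/2}$, we have $\|u\|_{C^m}\leq C_m\Lambda\lambda^{m/2}$. Hence $\|\Jo u-u\|_{C^2}\leq C_m\Lambda^3\lambda^{2-m/2}$ for every $m\geq2$.
\end{proof}

\section{Construction and convergence of the iteration}\label{sec:conv}

Fix $\rho\in C_c^\infty(1,6)$ with $\rho=1$ on $[2,5]$. The $k$-th \emph{layer} is $L_k:=\{1\leq\Lambda_k\sigma\leq6\}$. The layers are disjoint and contained in $\{\sigma<1/4\}$.

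Let an integer $k_0\geq1$ and amplitudes $a_k\in(0,1]$, $k>k_0$, be given. In $L_k$, the notations of Section \ref{sec:profiles} are used with $\Lambda=\Lambda_k$ and $a=a_k$. We choose $k_0$ and the $a_k$ only at the end, which is possible because all estimates are uniform with respect to them.

\subsection{The reference function}

\begin{prop}\label{prop:ref}
There exist a function $U$, smooth in $\{\sigma>0\}$, and profiles $U_k$, $k>k_0$, of zero mean and supported in $L_k$, such that $\yr:=U+\sum_{k>k_0}U_k^\sharp$ satisfies
\begin{gather}
|\partial_{t,x'}^\alpha\partial_s^iU|\leq C_{\alpha i}\,\sigma^{-i},\qquad U_k=a_k\rho(\Lambda_k\sigma)F+O_+(\Lambda_k^{7-b}),\label{eq:ref1}\\
|\partial_{t,x}^\alpha R(\yr)|\leq C_{\alpha N}\,\sigma^N\qquad\text{for all }\alpha,N .\label{eq:ref2}
\end{gather}
If $a_k\Lambda_k^N\to0$ for every $N$, then $\yr-v$ extends to a flat function.
\end{prop}

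\begin{proof}
We work in $0<s\leq1/2$ and obtain $\yr=v$ for $s\geq1/4$. The other half of the slab is treated in the same way, integrating from $s=1$.

For $n\in\Z$, let $\So^n$ be the class of profiles $Y$ such that $Y^*$ is supported in $\bigcup_{k>k_0}L_k$ and
$$|\partial_{t,x'}^\alpha\partial_s^i\partial_\theta^\beta\,\Pi_jY|\leq C_{\alpha i\beta}\,a(s)^j\,s^{n-i-2|\beta|},$$
where $a(s)=a_k$ on $L_k$ and $a(s)=1$ elsewhere. On $L_k$, this means that $\Pi_jY=\Ot(a_k^j\Lambda_k^{-n})$. Outside the layers, $\Lo$ and $\Lo'$ act as $P$. By Section \ref{sec:profiles},
$$\So^n\So^{n'}\subset\So^{n+n'},\qquad \Lo'\So^n\subset\So^{n-b-3},\qquad \Lo\So^n\subset\So^{n-2b-4},$$
and $\mu^{-2}\To$ maps the elements of $\So^n$ of zero mean to $\So^{n+2b-4}$.

Start from $Y_0:=v+A\in\So^0$, where $A:=\sum_{k>k_0}a_k\rho(\Lambda_ks)F$. We construct $Y_l\in\So^0$ so that $R_l:=\Lo Y_l+g(Y_l)-h$ satisfies
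\begin{equation}\label{eq:ind1}
\av{R_l}\in\So^l,\qquad R_l^*\in\So^{l-b-3}.
\end{equation}
This holds for $l=0$, because $\Lo A=\Lo'A$ has zero mean. Given \eqref{eq:ind1}, set $Y_{l+1}:=Y_l+z_l-Z_l$ with
$$z_l:=\int_0^s(s-s')\av{R_l}(t,x',s')\,ds'\in\So^{l+2},\qquad Z_l:=\mu^{-2}\To R_l^*\in\So^{l+b-7}.$$
Then $R_{l+1}=Qz_l+g(Y_{l+1})-g(Y_l)-\Lo'Z_l$. The last term has zero mean and belongs to $\So^{l-10}$. The remaining expression belongs to $\So^{l+2}$. This proves \eqref{eq:ind1} for $l+1$.

Let $\chi$ be a cutoff equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Put
$$Y:=Y_0+\sum_{l\geq0}\chi(s/\epsilon_l)(z_l-Z_l).$$
We take $\epsilon_l\leq2^{-l-2}$ so small that the first $l$ seminorms of $\chi(s/\epsilon_l)z_l$ in $\So^{l+1}$, and those of $\chi(s/\epsilon_l)Z_l$ in $\So^{l+b-8}$, are at most $2^{-l}$. This choice is independent of $k_0$ and $(a_k)$. Then $Y^*-A\in\So^{b-7}$, and $Y-Y_l\in\So^l$ for all $l$. It follows that $\Lo Y+g(Y)-h\in\So^{l-2b-4}$ for all $l$.

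Let $U:=\av Y$, and let $U_k$ be the part of $Y^*$ in $L_k$. After the substitution $\sharp$, each derivative costs a fixed power of $1/s$. This gives \eqref{eq:ref1} and \eqref{eq:ref2}.

Finally, assume that $a_k\Lambda_k^N\to0$ for all $N$. Since $R(v)$ is flat, $A$ and $R_0$ decay faster than any power of $s$, with all their derivatives. The operations above lose only fixed powers of $s$, so by induction the same holds for every $z_l$ and $Z_l$. As $Y-Y_l\in\So^l$ for all $l$, it holds for $Y-v$, hence for $\yr-v$.
\end{proof}

The iterates will have the form
\begin{equation}\label{eq:yk}
y_k:=U+\sum_{j\geq k}U_j^\sharp+u_k,\qquad k>k_0,
\end{equation}
where $u_k$ collects the corrections and the pumps already used. We say that $u$ is \emph{$k$-admissible} if
$$\operatorname{supp}u\subset\{\sigma\geq1/(2\Lambda_{k-1})\},\qquad \|u\|_{C^m}\leq\Theta_m\Lambda_k^{(m+1)/p}\quad\text{for all }m\geq0 .$$
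Since $\Lambda_k^{1/p}=\Lambda_{k-1}^{4b+4}$, Lemma \ref{lem:J} with $\Lambda=\Lambda_{k-1}$ produces $k$-admissible functions. The stability of the linearized equation will be governed by the norm
$$[u]:=\Big(\int_0^1\sup_{t,x'}|u|^{p-1}\,ds\Big)^{1/(p-1)} .$$

\subsection{Initialization for large data}\label{sec:init}

The residual of $\yr$ is small only near the faces. We remove it elsewhere with pumps of large amplitude. They are placed on a set of small measure, so that $[u]$ stays bounded.

\begin{prop}\label{prop:init}
There is a constant $M$ such that, for $k_0$ large enough and for any amplitudes $(a_k)$, some $(k_0+1)$-admissible function $u$ satisfies
$$[u]\leq M,\qquad |R(\yr+u)|\leq\Lambda_{k_0+1}^{-Kn_0}.$$
\end{prop}

\begin{proof}
Let $\Lambda:=\Lambda_{k_0}$, $\delta:=\Lambda^{-1/2}$ and $J:=1/\delta-2$, which is an integer. In this proof $a$ is the large number defined by $a^{p-1}=1/\delta$. Set
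$$A:=a\sum_{j=1}^J\rho\big(\Lambda(s-j\delta)\big)F,\qquad E:=\bigcup_{j=1}^J\Big[j\delta+\frac1\Lambda,\,j\delta+\frac6\Lambda\Big],\qquad \varpi:=1+a^{p-1}1_E(s).$$
The integral of $\varpi$ over each cell $[j\delta,(j+1)\delta]$ is at most $6\delta$.

\smallskip
\emph{Step 1: moving a source to the pumps.} Let $\eta$ be a constant, and let $r=\Ot(\eta\varpi)$ be a function supported in $\{\sigma\geq\delta\}$. We claim that
\begin{equation}\label{eq:split}
r=r_1+\partial_s^2z,\qquad r_1=\Ot(a^{p-1}\eta),\qquad z=\Ot(\delta\eta),
\end{equation}
where $z$ is supported in $\{\sigma\geq\delta\}$ and $A=aF$ on the support of $r_1$.

Take $\vartheta\in C_c^\infty(2,5)$ with integral $1$, and put $\vartheta_j:=\Lambda\vartheta(\Lambda(s-j\delta))$. Let $m_j(t,x')=\Ot(\delta\eta)$ be the integral of $r$ over the $j$-th cell. The primitive of $r-\sum_jm_j\vartheta_j$ from $s=0$ vanishes at the endpoints of all cells. It is therefore $\Ot(\delta\eta)$, and so is its integral $m(t,x')$ over $[0,1]$. Set
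$$r_1:=\sum_{j=1}^Jm_j\vartheta_j+\frac m{1-3\delta}(\vartheta_1-\vartheta_J).$$
The primitive of $\vartheta_1-\vartheta_J$ has integral $1-3\delta$. Hence the second primitive $z$ of $r-r_1$ vanishes for $\sigma\leq\delta$. Since $\delta\Lambda=a^{p-1}$, we obtain \eqref{eq:split}.

\smallskip
\emph{Step 2: induction.} On $\{\sigma\geq\delta\}$ we have $\yr=U=\Ot(1)$. Let $\zeta=\Ot(1)$ be a cutoff equal to $0$ for $\sigma\leq\delta$ and to $1$ for $\sigma\geq2\delta$. We construct profiles $W_l=A+\Ot(1)$, supported in $\{\sigma\geq\delta\}$ and with $W_l^*$ supported in $E$, such that
$$R_l:=\Lo W_l+g(U+W_l)-g(U)+\zeta R(\yr)$$
satisfies, with $\eta:=a^{-l}$,
\begin{equation}\label{eq:ind2}
\av{R_l}=\Ot(\eta\varpi),\qquad R_l^*=\Ot(\mu\Lambda^4\eta).
\end{equation}
Note that $R_l^*$ is then supported in $E$. The choice $W_0:=A$ is suitable. Indeed $\Lo A=\Lo'A=\Ot(a\mu\Lambda^3)$ has zero mean, $g(U+A)-g(U)=cA^p+\Ot(a^{p-1}1_E)$, and $\av{A^p}=0$.

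Given \eqref{eq:ind2}, apply \eqref{eq:split} to $r=\av{R_l}$. Set $W_{l+1}:=W_l+z-Z-B$, where
$$Z:=\mu^{-2}\To R_l^*=\Ot(\eta/\Lambda),\qquad B:=\frac{\Bo r_1}{pc\,a^{p-1}}=\Ot(\eta).$$
Both $Z$ and $B$ have zero mean and are supported in $E$. We have $g(U+W_{l+1})-g(U+W_l)=V(z-Z-B)$ for a profile
$$V=pcA^{p-1}+\Ot(1+a^{p-2}1_E)=\Ot(\varpi).$$
Consequently,
$$R_{l+1}=(r_1-VB)+(Q+V)z-VZ-\Lo'(Z+B).$$
By Lemma \ref{lem:B}, the mean of the first term is $\Ot(a^{p-2}\eta1_E)$. The next two terms are $\Ot(\delta\eta\varpi)$, and the last one has zero mean. So $\av{R_{l+1}}=\Ot(\eta\varpi/a)$. All the terms are $\Ot(\mu\Lambda^3\eta)$, and $a\leq\Lambda$. This proves \eqref{eq:ind2} for $l+1$.

\smallskip
\emph{Step 3: conclusion.} We have $R(\yr+W_l^\sharp)=(1-\zeta)R(\yr)+R_l^\sharp$. By \eqref{eq:ref2}, the first term is bounded by $C_N\Lambda^{-N}$ for every $N$. We fix $l$, depending only on $d$ and $p$, so that the second is bounded by $C\Lambda^{-\kappa Kn_0-1}$. Moreover $|W_l|\leq C(1+a1_E)$ and $a^{p-1}|E|\leq5$, so $[W_l^\sharp]\leq C$. By Lemma \ref{lem:J}, $u:=\Jo W_l^\sharp$ has the required properties for $k_0$ large.
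\end{proof}

\subsection{One step of the iteration}

\begin{prop}\label{prop:step}
For every integer $n\geq n_0$ there is an integer $k(n)$, independent of $k_0$ and of the amplitudes, with the following property. Assume that $k>k_0$, $k\geq k(n)$ and $a_k=\Lambda_k^{-n}$. Let $u_k$ be $k$-admissible, with
$$[u_k]\leq M+1,\qquad |R(y_k)|\leq\Lambda_k^{-Kn}.$$
Then there is a $(k+1)$-admissible function $u_{k+1}$ such that
$$|R(y_{k+1})|\leq\Lambda_{k+1}^{-K(n+1)},\qquad |y_{k+1}-y_k|\leq a_k,\qquad |u_{k+1}-u_k|\leq\Lambda_k^{-1}.$$
\end{prop}

\begin{proof}
Write $\Lambda=\Lambda_k$, $a=a_k$ and $\lambda=\Lambda^{1/p}$. We work in $X_\Lambda:=\{\sigma\geq1/\Lambda\}$. There $y_k=Y^\sharp$, with $Y:=U+U_k+u_k=O(\lambda)$.

\smallskip
\emph{Step 1: the potential $V:=g'(Y)$.} Its oscillating part is supported in $L_k$, where $u_k=0$. By \eqref{eq:rules} and \eqref{eq:ref1}, on $L_k$,
\begin{equation}\label{eq:V}
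V=O_+(1),\qquad V=g'\big(U+a\rho(\Lambda\sigma)F\big)+O_+(\Lambda^{7-b}).
\end{equation}
Outside the support of $u_k$ we have $V=O(1)$. On this support, $|\partial^\alpha Y|\leq C_\alpha\lambda^{|\alpha|+1}$, and so $|\partial^\alpha V|\leq C_\alpha\lambda^{|\alpha|+p-1}$. Using also $[u_k]\leq M+1$, we get
\begin{equation}\label{eq:Vbar}
|\partial_{t,x}^\alpha\av V|\leq C_\alpha\Lambda^{\max(1,|\alpha|)},\qquad \int\sup_{t,x'}|\av V|\,ds\leq C .
\end{equation}
Thus Lemma \ref{lem:lin} of the appendix applies to $P+\av V$.

\smallskip
\emph{Step 2: the error.} Let $\zeta=O(1)$ be a cutoff equal to $0$ for $\Lambda\sigma\leq6$ and to $1$ for $\Lambda\sigma\geq7$. Put $e:=\zeta R(y_k)=\zeta R(U+u_k)$. Then $e=O(\Lambda^2)$ and $|e|\leq a^{4p+2}$. We apply the interpolation inequality
\begin{equation}\label{eq:interp}
\|e\|_{C^m}\leq C_m\|e\|_{C^0}^{1/2}\|e\|_{C^{2m}}^{1/2}
\end{equation}
in the variables $(\Lambda t,\Lambda x)$. It gives $e=O(\Lambda a^{2p+1})$, hence $e=O(a^{2p})$.

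\smallskip
\emph{Step 3: induction.} We construct profiles $W_l=O_-(\Lambda^{d+7}a^{2p})$, supported in $\{\Lambda\sigma\geq3\}$ and with $W_l^*$ supported in $L_k$, such that
$$R_l:=\Lo W_l+g(Y+W_l)-g(Y)+e$$
satisfies, with $\eta:=a^{2p}\Lambda^{-l}$,
\begin{equation}\label{eq:ind3}
\av{R_l}=O(\eta),\qquad R_l^*=O_-(\mu^2\Lambda^{-5}\eta).
\end{equation}
Note that $R_l$ has the same support properties as $W_l$. Also $W_l=O(a^p)$, by \eqref{eq:rules} and $a\leq\Lambda^{-d-8}$. We start from $W_0:=0$.

Assume \eqref{eq:ind3} and let $r:=\av{R_l}$. Lemma \ref{lem:lin} provides $z=O(\Lambda^d\eta)$ with $(P+\av V)z=r$. Let $\chi(s)=O(1)$ be a cutoff equal to $0$ for $\Lambda\sigma\leq3$ and to $1$ for $\Lambda\sigma\geq4$. The function
$$r_1:=r-(P+\av V)(\chi z)=(1-\chi)r+2\chi'\partial_sz+\chi''z=O(\Lambda^{d+2}\eta)$$
is supported in $\{3\leq\Lambda\sigma\leq4\}$, where $\rho(\Lambda\sigma)=1$. Set $W_{l+1}:=W_l-\chi z-Z-B$, where
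$$Z:=\mu^{-2}\To R_l^*=O_-(\eta/\Lambda),\qquad B:=\frac{\Bo r_1}{pc\,a^{p-1}}=O_-(\Lambda^{d+7}\eta).$$
The bound for $B$ uses that $B$ has level $p-1$. We have $W_{l+1}-W_l=O_-(\Lambda^{d+7}\eta)$, and
\begin{equation}\label{eq:new}
R_{l+1}=(r_1-VB)-VZ-V^*\chi z-\Lo'(Z+B)+G,
\end{equation}
where $G:=g(Y+W_{l+1})-g(Y+W_l)-V(W_{l+1}-W_l)$. Since $g''(Y+O(1))=O(\Lambda)$, Taylor's formula and \eqref{eq:rules} give
$$G=O\big(\Lambda\cdot a^{1-p}\Lambda^{d+7}a^{2p}\cdot a^{1-p}\Lambda^{d+7}\eta\big)=O(a^2\Lambda^{2d+15}\eta)=O(\eta/\Lambda).$$

By \eqref{eq:rules} and \eqref{eq:V}, every term of \eqref{eq:new} is $O_-(\mu\Lambda^{d+10}\eta)$. As $b=d+16$, this weight equals $\mu^2\Lambda^{-6}\eta$. This is the required bound for $R_{l+1}^*$.

It remains to estimate the mean. The terms $V^*\chi z$ and $\Lo'(Z+B)$ have zero mean, and $\av{VZ}=O(\eta/\Lambda)$ by \eqref{eq:rules}. For $j<p-1$ the profile $F^j$ has no mode of level $p-1$, so $\av{F^jB}=0$. Hence \eqref{eq:V} and Lemma \ref{lem:B} yield
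$$\av{VB}=pc\,a^{p-1}\av{F^{p-1}B}+O(\Lambda^{7-b}\Lambda^{d+7}\eta)=r_1+O(\eta/\Lambda).$$
Thus $\av{R_{l+1}}=O(\eta/\Lambda)$, which proves \eqref{eq:ind3} for $l+1$.

\smallskip
\emph{Step 4: conclusion.} Extend $W_l$ by zero. Then
$$R(y_k+W_l^\sharp)=(1-\zeta)R(y_k)+R_l^\sharp .$$
We have $y_k=\yr$ in $\{\Lambda\sigma\leq8\}$. By \eqref{eq:ref2}, the first term is therefore bounded by $C_N\Lambda^{-N}$ for every $N$. We fix $l$, depending only on $n$, $d$ and $p$, so that the second is bounded by $C\Lambda^{-\kappa K(n+1)-1}$. Set
$$u_{k+1}:=\Jo\big((u_k+U_k+W_l)^\sharp\big).$$
By Lemma \ref{lem:J}, $u_{k+1}$ is $(k+1)$-admissible for $k$ large, and $\|y_{k+1}-y_k-W_l^\sharp\|_{C^2}\leq C_N\Lambda^{-N}$ for every $N$. Finally $|W_l|\leq Ca^p$ and $|U_k|\leq C\Lambda^{-2}$. The three estimates follow once $k$ exceeds a threshold $k(n)$.
\end{proof}

\subsection{Proof of the existence part of Theorem \ref{th:side}}

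Fix $k_0\geq k(n_0)$, large enough for Proposition \ref{prop:init}. Define $n_{k_0+1}:=n_0$ and, for $k>k_0$,
$$n_{k+1}:=n_k+1\quad\text{if } k+1\geq k(n_k+1),\qquad n_{k+1}:=n_k\quad\text{otherwise}.$$
Then $k\geq k(n_k)$ for all $k>k_0$, and $n_k\to\infty$. We take $a_k:=\Lambda_k^{-n_k}$. By Proposition \ref{prop:ref}, $\yr-v$ is flat.

Proposition \ref{prop:init} gives $u_{k_0+1}$. Proposition \ref{prop:step} then gives all the $u_k$, with $|R(y_k)|\leq\Lambda_k^{-Kn_k}$. The condition $[u_k]\leq M+1$ persists because $\sum_k\Lambda_k^{-1}\leq1$.

The difference $y_{k+1}-y_k=u_{k+1}-u_k-U_k^\sharp$ vanishes near the faces. By admissibility and \eqref{eq:ref1}, its $C^m$ norm is at most $C_m\Lambda_{k+1}^{m+1}$, with $C_m$ independent of $k$ and $n_k$. Its $C^0$ norm is at most $\Lambda_k^{-n_k}$. By \eqref{eq:interp},
\begin{equation}\label{eq:rate}
\|y_{k+1}-y_k\|_{C^m(X)}\leq C_m\,\Lambda_k^{\kappa(m+1)-n_k/2}.
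\end{equation}
Since $n_k\to\infty$, the sequence $(y_k)$ converges in $C^\infty(X)$. Its limit $y$ satisfies $R(y)=0$, and $y-v$ is flat as a limit of flat functions. This proves \eqref{eq:goal}. \qed

\section{Necessity of \ref{H1} and exact tracking}\label{sec:control}

\subsection{End of the proof of Theorem \ref{th:side}}

Assume first that $g$ is affine. Take $h=g(0)$, $\phi_0=0$ and $\phi_1\in C_c^\infty(\mathcal O)\setminus\{0\}$. If $y$ solves \eqref{eq:side}, its odd extension in $x_d$ is a smooth solution of $\Box y+g'(0)y=0$ in $\mathcal O\times(-L,L)$. We use three classical facts on the analytic wave front set $WF_A$ \cite[Theorems 8.6.1, 8.5.1 and 8.5.6]{Ho}.
\begin{itemize}
\item For a solution of a linear homogeneous equation with analytic coefficients, $WF_A$ lies in the characteristic set. Thus $WF_A(\partial_{x_d}y)\subset\{|\tau|=|\xi|\}$.
\item $WF_A$ of the trace on a noncharacteristic hyperplane lies in the projection of this set. Thus $WF_A(\phi_1)\subset\{|\tau|\geq|\xi'|\}$.
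\item $WF_A$ contains the exterior conormals of the support. Thus $dx_1\in WF_A(\phi_1)$ at a point of $\operatorname{supp}\phi_1$ where $x_1$ is maximal.
\end{itemize}
The last two statements are contradictory. The same argument shows that requirement (a) of Theorem \ref{th:track} cannot in general be met for affine $g$, if the relative interior of $\Gamma$ meets $\Omega\setminus\overline\omega$.

Assume now that $g$ has even degree at least $2$, so that $c\,g(r)\geq c'r^2-C$ with $c'>0$. Take $h=0$ and $\phi_1=0$. Let $\chi\in C_c^\infty(\mathcal O)\setminus\{0\}$. Then $|\Box(\chi^4)|\leq C\chi^2$. Multiplying the equation by $c\chi^4$ gives
$$c\int_{\mathcal O}\psi_1\chi^4=\int_0^L\!\!\int_{\mathcal O}\big(c\,g(y)\chi^4+c\,y\,\Box(\chi^4)\big)\geq-C',$$
with $C'$ independent of $y$. This fails for a suitable constant $\psi_1$. \qed

\subsection{Proof of Theorem \ref{th:track}}

A \emph{timelike slab} is a set $S=\{\alpha<x\cdot\mathbf e-\beta t<\alpha'\}$ with $|\mathbf e|=1$ and $|\beta|<1$. Theorem \ref{th:side} allows us to remove any source located in such a slab without changing the solution outside it.

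\begin{prop}\label{prop:remove}
Assume \ref{H1}. Let $S$ be a timelike slab and $\mathcal K\subset\R^{1+d}$ a compact set. Let $v,e\in C^\infty(\R^{1+d})$, with $e=0$ outside $S$. There exists $y\in C^\infty(\R^{1+d})$ such that
$$y=v\ \text{ outside } S,\qquad \Box y+g(y)=\Box v+g(v)-e\ \text{ near }\mathcal K .$$
\end{prop}

\begin{proof}
By Poincar\'e invariance, we may assume that $S=\{0<x_d<L\}$. Let $\mathcal O$ contain the projection of $\mathcal K$. Let $\widetilde y$ solve \eqref{eq:side} with $h:=\Box v+g(v)-e$ and with the Cauchy data of $v$ on both faces. Since $e$ vanishes to infinite order on the faces, the equation shows that $\widetilde y-v$ does too. We take $y:=v+\chi1_S(\widetilde y-v)$, where $\chi\in C_c^\infty(\mathcal O)$ equals $1$ near the projection of $\mathcal K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:track}]
Let $\mathcal K:=\overline{Q_T}$.

\smallskip
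\emph{Step 1.} We find $\widehat y\in C^\infty(\R^{1+d})$ which solves $\Box\widehat y+g(\widehat y)=0$ on $\mathcal K$ and meets the requirement. In case (a), we apply Theorem \ref{th:side} on each side of the hyperplane, with $L$ and $\mathcal O$ large. The two solutions match to infinite order on the hyperplane, and we cut the result off away from $\mathcal K$.

In case (b), we first cut $v$ off so that it is defined everywhere. Then $e:=\Box v+g(v)$ vanishes near $[0,T]\times\mathcal D$. The spatial projection of $\mathcal K\cap\operatorname{supp}e$ is compact and disjoint from the convex set $\mathcal D$. It is thus covered by finitely many open slabs $S_j\subset\R^d$ which do not meet $\mathcal D$. Choose $\chi_j\in C_c^\infty(S_j)$ with $\sum_j\chi_j=1$ on this projection. By Proposition \ref{prop:remove}, we remove the sources $\chi_je$ one after the other. This leaves $v$ unchanged on $\R\times\mathcal D$.

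\smallskip
\emph{Step 2.} After a translation, $\overline\Omega\subset\{0\leq x\cdot\mathbf e\leq\ell(\Omega)\}$ for a unit vector $\mathbf e$. Choose $\beta\in(0,1)$ and $\epsilon>0$ with $\beta\min(T_1,T-T_2)>\ell(\Omega)+2\epsilon$. Consider the timelike slabs
$$S^{\rm in}:=\{\epsilon<\beta t-x\cdot\mathbf e<2\epsilon\},\qquad S^{\rm out}:=\{\epsilon<\beta(T-t)-x\cdot\mathbf e<2\epsilon\}.$$
In $\mathcal K$, the first separates $\{t=0\}$ from $\{t\geq T_1\}$, and the second separates $\{t\leq T_2\}$ from $\{t=T\}$.

Extend $y^{\rm in}$ and $y^{\rm out}$ smoothly to $\R^{1+d}$. Using cutoffs, pass from $y^{\rm in}$ to $\widehat y$ strictly inside $S^{\rm in}$, and from $\widehat y$ to $y^{\rm out}$ strictly inside $S^{\rm out}$. On $\mathcal K$, the resulting error is the sum of two smooth functions supported in these slabs. We remove them by Proposition \ref{prop:remove}. This gives a solution $\widetilde y$ on $\mathcal K$ which equals $y^{\rm in}$ near $t=0$, $\widehat y$ for $T_1\leq t\leq T_2$, and $y^{\rm out}$ near $t=T$.

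\smallskip
\emph{Step 3.} Let $\zeta\in C_c^\infty(\Omega)$ equal $1$ near $\Omega\setminus\omega$ and near $\Gamma$ or $\mathcal D$. Let $\chi(t)$ equal $1$ near $0$ and $0$ near $T$. Then
$$y:=\zeta\widetilde y+(1-\zeta)\big(\chi y^{\rm in}+(1-\chi)y^{\rm out}\big),\qquad f:=\Box y+g(y)$$
have all the required properties.
\end{proof}

\section{Conclusion and further comments}\label{sec:comments}

Under \ref{H1}, the multi-dimensional semilinear wave equation can be solved sidewise and is exactly controllable in the tracking sense. The linear equation has neither property.

\paragraph{Tracking a boundary flux.}
Let $d=3$, $g(r)=r^3$ and $\Omega\subset\{x_3>0\}$. Let $\Gamma_1$ be the closure of $\partial\Omega\cap\{x_3>0\}$, and let $\omega$ be the intersection of $\Omega$ with a neighborhood of $\Gamma_1$ only. Let $\Gamma\subset\partial\Omega\setminus\Gamma_1$ be compact.

Given $\tau>0$ and a smooth $\phi_1$, apply Theorem \ref{th:side} with $h=0$ and $\phi_0=0$, and cut the solution off near $\Gamma_1$. This gives a trajectory of \eqref{eq:wave} on $[0,\tau]$ with $\partial_{x_3}y=\phi_1$ on $[0,\tau]\times\Gamma$. A ray reflects at most once before meeting $\omega$, so the geometric control condition holds. Under this condition, any two states of finite energy of the cubic equation can be joined in some finite time \cite[Theorem 1.3]{JL}. Hence any smooth flux on the uncontrolled wall $\Gamma$ can be tracked exactly, between arbitrary initial and final states. Here the waiting times depend on the data.

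\paragraph{Entire solutions.}
Every point outside the compact set $\mathcal K_r:=\{|x|+|t|/2\leq r\}$ lies in a timelike slab disjoint from $\mathcal K_r$. Arguing as in Step 1 above, a smooth solution of $\Box y+g(y)=0$ near $\mathcal K_r$ agrees on $\mathcal K_r$ with a solution near $\mathcal K_{r+1}$. Under \ref{H1}, every germ of a smooth solution is therefore the germ of a smooth solution on all of $\R^{1+d}$. This includes focusing and supercritical equations. No decay at infinity is asserted.

\paragraph{Ill-posedness.}
The problem with data on $\{x_d=0\}$ alone remains ill posed, in agreement with \cite{Me2}. Its solution in the slab is never unique, since $(\psi_0,\psi_1)$ is arbitrary. For $d=1$ uniqueness holds, so the assumption $d\geq2$ is necessary in Theorem \ref{th:side}.

\paragraph{Link with Newton's method.}
Step 3 of Proposition \ref{prop:step} is a Newton iteration with frozen derivative. The resonance of Lemma \ref{lem:B} plays the role that the observability inequality plays in \cite{LM}. The sequence $(y_k)$ is minimizing for the least-squares functional $\frac12\|R(y)\|_{L^2}^2$. By \eqref{eq:rate}, $\|y-y_k\|_{C^m}\leq C_{mN}\,2^{-N\kappa^k}$ for all $m$ and $N$, so the convergence has order at least $\kappa$. The frequencies grow at a comparable rate, and we do not claim that the scheme is numerically practical.

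\paragraph{Open questions.}
The proof uses the flatness of the faces, which keeps the pumps of different layers apart. It does not cover curved timelike hypersurfaces, data of low regularity, or the logarithmic nonlinearities of \cite{FYZ,LM}. It gives no useful bound on the cost of the control.

\appendix
\section{Appendix: an estimate for the linearized wave equation}

The potentials met above are large, but they are bounded in $L^1_sL^\infty_{t,x'}$. This is enough to avoid exponential losses.

\begin{lemma}\label{lem:lin}
Let $V$ be a smooth function on $X_\Lambda=\{\sigma\geq1/\Lambda\}$ such that
$$|\partial_{t,x}^\alpha V|\leq C_\alpha\Lambda^{\max(1,|\alpha|)},\qquad \int\sup_{t,x'}|V|\,ds\leq C .$$
For every constant $\eta$ and every function $r=O(\eta)$, there exists $z=O(\Lambda^d\eta)$ such that $Pz+Vz=r$ in $X_\Lambda$.
\end{lemma}

\begin{proof}
Extend $V$ and $r$ to $t\in\R$ by $\Eo$, and by zero to the remaining values of $s$. We look for $z=e^{\gamma t}\widetilde z$ with $\gamma>0$. After Fourier transformation in $(t,x')$, the operator $e^{-\gamma t}Pe^{\gamma t}$ becomes $\mathsf q-\partial_s^2$, where
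$$\mathsf q=\varsigma^2+\beta^2,\qquad \varsigma:=\nu(\gamma+i\tau)-i\xi_1/\nu,\qquad \beta^2:=\xi_1^2/\nu^2+\sum_{1<j<d}\xi_j^2 .$$
Both factors of $\mathsf q=(\varsigma+i\beta)(\varsigma-i\beta)$ have real part $\nu\gamma$. So $\mathsf q$ has a square root with positive real part and modulus at least $\nu\gamma$. The kernel $e^{-\sqrt{\mathsf q}\,|s-s'|}/(2\sqrt{\mathsf q})$ therefore defines a right inverse
$$\mathcal G:L^1_sL^2_{t,x'}\to L^\infty_sL^2_{t,x'},\qquad \|\mathcal G\|\leq\frac1{2\nu\gamma},$$
which commutes with $\partial_{t,x'}$.

Fix $\gamma$, independent of $\Lambda$, such that $\|V\|_{L^1_sL^\infty_{t,x'}}\leq\nu\gamma$. The equation $\widetilde z=\mathcal G(e^{-\gamma t}r-V\widetilde z)$ is then solved by contraction. Taking difference quotients in $(t,x')$ and arguing by induction on $|\alpha|$, we obtain
$$\|\partial_{t,x'}^\alpha\widetilde z\|_{L^\infty_sL^2_{t,x'}}\leq C_\alpha\Lambda^{|\alpha|}\eta .$$
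The embedding $H^d\subset L^\infty$ in the $d$ variables $(t,x')$ gives $|\partial_{t,x'}^\alpha z|\leq C_\alpha\Lambda^{|\alpha|+d}\eta$ in $X_\Lambda$.

The equation $\partial_s^2z=Qz+Vz-r$ gives the corresponding bounds for $\partial_s^2z$. Those for $\partial_sz$ follow by interpolation in $s$, and those for higher normal derivatives by differentiating the equation. Finally, we replace $z$ by its real part.
\end{proof}

\end{document}
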